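# The dynamical sine-Gordon model on the plane up to $8\pi$, and a ratchet transition at $16\pi/3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mollified dynamical sine-Gordon equation converges globally in time, on the torus and on the whole plane, for every $\beta^2<8\pi$ and every mean-zero trigonometric polynomial nonlinearity. The limit depends only on the first harmonic. For $\beta^2\ge16\pi/3$ a constant drift is subtracted from the equation, and we prove that this subtraction is in general necessary. Thus the threshold $16\pi/3$ in the universality theorem of Hairer and Shen is sharp for that theorem as stated, and one additional counterterm removes it.

## 1. Introduction

Let $\xi$ be space-time white noise over $\mathbb T_R=\mathbb R^2/R\mathbb Z^2$, $R\ge1$, or over $\mathbb R^2$. A *mollifier* is a real $\rho\in C_c^\infty(\mathbb R^3)$ with $\int\rho=1$. We call a function *even* if it is invariant under $(t,x)\mapsto(t,-x)$. Put $\rho^\varepsilon(t,x)=\varepsilon^{-4}\rho(t/\varepsilon^2,x/\varepsilon)$, $\xi_\varepsilon=\rho^\varepsilon*\xi$, and
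$$a=\frac{\beta^2}{4\pi},\qquad \lambda_\varepsilon=C_\rho\varepsilon^{-a},\qquad F(u)=\sum_{q=1}^{q_*}\zeta_q\sin(q\beta u+\theta_q).$$
We study
$$\partial_tu_\varepsilon=\tfrac12\Delta u_\varepsilon+\lambda_\varepsilon F(u_\varepsilon)-c_\varepsilon+\xi_\varepsilon,\qquad u_\varepsilon(0)=u_0.\tag{1.1}$$
Let $Z_\varepsilon$ solve the linear equation ($F=0$, $c_\varepsilon=0$) with the same initial condition, and let $Z$ be its limit. Since $F$ is bounded and Lipschitz, (1.1) has a unique mild solution $u_\varepsilon=Z_\varepsilon+w_\varepsilon$ with $w_\varepsilon$ bounded on bounded time intervals. It is smooth for $t>0$.

### Previous results

* Hairer and Shen [HS, Theorem 1.1] proved convergence on the torus, locally in time, for $\beta^2<16\pi/3$, $c_\varepsilon=0$ and $u_0\in C^\eta$ with $\eta>-1/3$. Their limit depends on $F$ only through $(\zeta_1,\theta_1)$. They expected the threshold $16\pi/3$ to be artificial.
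* Chandra, Hairer and Shen [CHS] reached all $\beta^2<8\pi$ for a single harmonic. Their result is on the torus, local in time, and assumes $\rho$ even and $\eta>\beta^2/8\pi-1$.
* Global existence on the torus was proved up to about $4.53\pi$ in [CFW] and up to $6\pi$ by Bringmann and Cao [BC]. The a priori bounds of Esquivel and Schwarzfischer [ES] cover the full subcritical regime in finite volume.
* The problem on the plane is raised in [BC, Remark 1.2], where even local existence is described as unclear. Shen, Zhu and Zhu [SZZ] solve the generalised parabolic Anderson model on $\mathbb R^2$. They expect, but do not prove, that their method treats sine-Gordon for $\beta^2<4\pi(\sqrt5-1)\approx4.94\pi$.

### New results

**Theorem 1.** *Let $0<\beta^2<8\pi$ and $1-8\pi/\beta^2<\eta<0$. If $\beta^2\ge6\pi$, assume that $\rho$ is even. There are constants $\gamma(\beta,\eta)>0$, $C_\rho(\beta)>0$ and $c_\varepsilon(\beta,F,\rho)\in\mathbb R$ such that the following holds. Suppose that $u_0\in C^\eta$ on the torus, or that $(1+|x|^2)^{-\gamma/2}u_0\in C^\eta$ on the plane. The initial condition may depend on $\xi$.*

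*(a) As $\varepsilon\to0$, $w_\varepsilon$ converges in probability to a process $w$, locally uniformly in $t\in[0,\infty)$ and $x$. Hence $u=Z+w$ satisfies $u_\varepsilon-u\to0$ in probability in $C([0,T];C^{-s}_{\rm loc})$ for all $T,s>0$. The limit is unchanged if $u_0$ is replaced by data converging to it in the above norm.*

*(b) The limit does not depend on $\rho$, or on $\zeta_q,\theta_q$ for $q\ge2$.*

*(c) One has $c_\varepsilon=0$ if $\beta^2<16\pi/3$. One also has $c_\varepsilon=0$ whenever $F(u_*+\cdot)$ is odd for some $u_*$, in particular for a single harmonic.*

*(d) The process $w$ on the plane is the locally uniform limit in probability, as $R=2^n\to\infty$, of the corresponding processes on $\mathbb T_R$ with periodised noise and data.*

**Theorem 2.** *Let $16\pi/3\le\beta^2<8\pi$, $q_*=2$ and $\rho$ be even. Then*
$$c_\varepsilon=(\kappa+o(1))\,\varepsilon^{4-3a},\qquad \kappa=-\tfrac14\beta^2C_\rho^3\,I(\rho)\,\zeta_1^2\zeta_2\sin(2\theta_1-\theta_2),$$
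*where $I(\rho)$ is the integral (8.1). It is nonzero for a dense set of even mollifiers, including some nonnegative ones. Suppose that $\kappa\ne0$, and let $\bar u_\varepsilon$ solve (1.1) on a torus with the term $c_\varepsilon$ omitted.*

*(a) If $\beta^2>16\pi/3$, then $(\bar u_\varepsilon-Z_\varepsilon)/c_\varepsilon\to t$ locally uniformly, in probability. So $\bar u_\varepsilon$ diverges at every positive time.*

*(b) If $\beta^2=16\pi/3$, then $\bar u_\varepsilon$ converges to a limit $\bar u$, and $(\bar u(t)-u(t))/t\to\kappa$ in probability as $t\downarrow0$. So the limit depends on the second harmonic.*

To my knowledge, four things are new:

1. the construction on the plane throughout the subcritical regime;
2. universality with respect to $F$ for $\beta^2\ge16\pi/3$;
3. the necessity of $c_\varepsilon$ from $16\pi/3$ on;
4. the range of initial regularity, which is larger than that of [HS, CHS, BC] for every $\beta$.

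We make no claim for $\beta^2\ge8\pi$.

**Method.** We use Duch's flow equation [D]; see [CF] for non-polynomial equations. All nonlinear stochastic estimates follow from one averaging estimate, Proposition 4. Its proof uses the complex shift of McBryan and Spencer [MS], and the splitting into charged and neutral parts familiar from the static model [DH]. Comparison with solutions started from constants is the idea of [ES]. Exponential weights were used for singular equations on the plane in [HL]. The drift $c_\varepsilon$ is a noise-induced ratchet current, a phenomenon known in physics [M]. From [HS] we use only elementary covariance estimates.

## 2. Functionals and their norms

For $z=(t,x)$ let $\|z\|=\max(|t|^{1/2},|x_1|,|x_2|)$, with closed balls $B(z,\ell)$ and $B_\ell=B(0,\ell)$. Put $\ell\cdot z=(\ell^2t,\ell x)$ and $f^\ell(z)=\ell^{-4}f(\ell^{-1}\cdot z)$. Multi-indices have parabolic degree $|\alpha|=2\alpha_0+\alpha_1+\alpha_2$. We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm. Implicit constants never depend on $\varepsilon$, on scales, on base points or on the period $R$. We always take $\varepsilon$ small.

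Let $L=\partial_t-\frac12\Delta$, with heat kernel $G$ and semigroup $P_t$. Put $N=\lfloor2/(2-a)\rfloor$. Fix an even smooth cutoff $\chi$, equal to $1$ near $0$ and supported in $B_{1/(100N)}$. Set $K_\mu(z)=G(z)\chi(\mu^{-1}\cdot z)$ and $K=K_1$. Then
$$\mu\partial_\mu K_\mu=\mu^2g^\mu,\qquad LK_\mu=\delta_0-m^\mu,\tag{2.1}$$
where $g,m$ are smooth, even and supported in $B_{1/(100N)}$, and $\int m=1$.

A *functional of range $\ell$* is a finite sum of maps
$$H[\varphi](z)=\int\exp\Big(i\beta\sum_{j=1}^nq_j\varphi(z-y_j)\Big)\,\pi_z(dy_1\cdots dy_n),\qquad q_j\in\mathbb Z,$$
acting on smooth complex functions $\varphi$. Here the $\pi_z$ are complex measures on $B_\ell^n$, measurable in $z$, with locally bounded total variation. Such a map is entire in $\varphi$ and unchanged by $\varphi\mapsto\varphi+2\pi/\beta$.

For an integer $r\ge3$ define
$$|\varphi|_{r,\ell;U}=\max_{|\alpha|\le r}\ell^{|\alpha|}\sup_U|\partial^\alpha\varphi|,\qquad [\varphi]_{\ell,z}=\inf_{c\in\mathbb R}|\varphi-c|_{r,\ell;B(z,3\ell)}.$$
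We omit $U$ when $U=\mathbb R^3$. Let $\mathcal T_{r,\ell,z}$ be the set of smooth $\omega$ supported in $B(z,\ell)$ with $|\omega|_{r,\ell}\le\ell^{-4}$. Define
$$[\![H]\!]_{r,\ell,z}=\sup\big\{e^{-r|\varphi|_{r,\ell}}\,|\langle H[\varphi],\omega\rangle|:\ \varphi\in C_b^\infty,\ \omega\in\mathcal T_{r,\ell,z}\big\}.$$
This seminorm decreases in $r$. We use three elementary properties.

**Localisation.** If $H$ has range $\ell$, $\omega\in\mathcal T_{r,\ell,z}$ and $j\le2$, then
$$|\langle D^jH[\varphi](\psi_1,\dots,\psi_j),\omega\rangle|\lesssim[\![H]\!]_{r,\ell,z}\,e^{C[\varphi]_{\ell,z}}\prod_i|\psi_i|_{r,\ell;B(z,3\ell)}.\tag{2.2}$$
For $j=0$, subtract a multiple of $2\pi/\beta$ from $\varphi$ and cut off outside $B(z,2\ell)$. The other cases follow from Cauchy's estimate.

**Splitting.** Let $\nu\le\ell$. By a partition of unity, every $\omega\in\mathcal T_{r,\ell,z}$ is a bounded multiple of an average of functions $\omega_i\in\mathcal T_{r,\nu,z_i}$. The points $z_i\in B(z,2\ell)$ do not depend on $\omega$. Hence
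$$[\![H]\!]_{r,\ell,z}\lesssim\operatorname{average}_i[\![H]\!]_{r,\nu,z_i}.\tag{2.3}$$

**Products.** Put $(H\star_\nu H')[\varphi]=DH[\varphi](\nu^2g^\nu*H'[\varphi])$. Derivatives of $g^\nu*H'[\varphi]$ are pairings of $H'[\varphi]$ with test functions at scale $\nu$. So if $H,H'$ have range $\nu$, then (2.2) gives
$$[\![H\star_\nu H']\!]_{r',\nu,z}\lesssim\nu^2[\![H]\!]_{r,\nu,z}\max_i[\![H']\!]_{r,\nu,z_i}\tag{2.4}$$
for some $r'=r'(r)$ and boundedly many points $z_i\in B(z,5\nu)$.

The next lemma moves the supremum over $\varphi$ and $\omega$ inside an expectation.

**Lemma 3.** *Let $H$ be a random functional of range $\ell$. Suppose that $\|\langle H[\varphi],\omega\rangle\|_p\le Me^{r|\varphi|_{r,\ell}}$ for all deterministic $\varphi$, $z$ and $\omega\in\mathcal T_{r,\ell,z}$. Then $\|[\![H]\!]_{r',\ell,z}\|_p\lesssim M$, where $r'$ depends only on $r$.*

*Proof.* Rescale to $\ell=1$, $z=0$. Take the Fourier modes of a large box and multiply them by a fixed cutoff equal to $1$ on $B_2$. Normalise the resulting functions $e_k$, $k\in\mathbb Z^3$, by $|e_k|_{r,1}=1$. If $r'\ge2r+8$, every $\varphi$ has an expansion
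$$\varphi=\sum_k\varphi_ke_k\ \text{ on }B_2,\qquad|\varphi_k|\le b_k|\varphi|_{r',1},\qquad \bar b:=\sum_kb_k<\infty,$$
where the $b_k$ depend only on $r$. A test function supported in $B_1$ has such an expansion globally.

Let $X_{k,n}$ be the symmetric $n$-linear form giving the $n$th Taylor term of $\varphi\mapsto\langle H[\varphi],e_k\rangle$ at $0$. Cauchy's estimate on the circle of radius $n/r$ gives $\|X_{k,n}(\varphi,\dots,\varphi)\|_p\lesssim M(er/n)^n$ for $|\varphi|_{r,1}\le1$. Polarisation then gives
$$\|X_{k,n}(e_{k_1},\dots,e_{k_n})\|_p\lesssim M(er)^n/n!.$$
Insert the expansions of $\varphi$ and $\omega$ and take absolute values. The supremum of $|\langle H[\varphi],\omega\rangle|$ over $\omega\in\mathcal T_{r',1,0}$ and $|\varphi|_{r',1}\le j$ then has $L^p$ norm $\lesssim Me^{er\bar bj}$. Multiply by $e^{-r'(j-1)}$ and sum over $j\ge1$, taking $r'>er\bar b$. ∎

## 3. The averaging estimate

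In this section the noise lives on $\mathbb R^3$. Let $\Phi=\Phi_\varepsilon=K*\xi_\varepsilon$.

Let $H$ be a deterministic functional which is translation invariant, meaning that $\pi_z$ does not depend on $z$. Write $H=\sum_qH_q$, where $H_q$ collects the terms of total charge $\sum_jq_j=q$. Then $H_q[u]$ is the average of $e^{-i\beta qc}H[u+c]$ over $c\in[0,2\pi/\beta]$. Put
$$H^\Phi[\varphi]=H[\Phi+\varphi],\qquad\|H\|_{r,\ell,p}=\big\|[\![H^\Phi]\!]_{r,\ell,0}\big\|_p,\qquad\langle H\rangle=\mathbb E\,H_0[\Phi](0).$$
By stationarity,
$$\langle H\rangle=\operatorname{average}_c\,\mathbb E\langle H^\Phi[c],\omega\rangle\quad\text{whenever }\textstyle\int\omega=1.\tag{3.1}$$
In particular $|\langle H\rangle|\lesssim\|H\|_{r,\ell,1}$.

**Proposition 4.** *Let $\varepsilon\le\mu\le\ell\le1$, and let $H$ as above have range $\mu$ and charges $|q|\le Nq_*$. Let $b=\min(a,1)$. For each $r$ there is $r'$ such that, for all $p\ge2$,*
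$$\|H-\langle H\rangle\|_{r',\ell,p}\lesssim(\mu/\ell)^b\,\|H\|_{r,\mu,2p},$$
*uniformly in $H$. One may take $b=a$ if $H_0=0$, or if $\rho$ is even and $H$ commutes with $x\mapsto-x$.*

*Proof.* Write $M=\|H\|_{r,\mu,2p}$. Constants $C$ inside exponentials will not depend on $p$.

**Step 1: decomposition into independent scales.** Choose a smooth partition $\sum_{j\ge0}\chi_j(k)^2=1$ in the frequency variable $k=(k_0,k')$. Take $\chi_j$ symmetric in $k_0$ and in $k'$, with $\chi_0$ compactly supported, $\chi_1$ supported in an annulus, and $\chi_j(k)=\chi_1(2^{1-j}\cdot k)$ for $j\ge1$. Put $\nu_j=2^{-j}$.

Let $\mathcal K_j$ have Fourier transform $\chi_j(k)\hat K(k)\hat\rho(\varepsilon\cdot k)$. By (2.1), $\hat K=(1-\hat m)/(ik_0+|k'|^2/2)$, which is a parabolic symbol of order $-2$. Also $\hat\rho(\varepsilon\cdot k)$ is a symbol of order $0$, uniformly in $\varepsilon$. Therefore
$$|\partial^\alpha\mathcal K_j(z)|\lesssim_{\alpha,n}\nu_j^{-2-|\alpha|}(1+\|z\|/\nu_j)^{-n}\quad\text{for all }\alpha,n.\tag{3.2}$$
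The proposition concerns only the law of $\Phi$. We may thus assume that $\Phi=\sum_j\Phi_j$, where $\Phi_j=\mathcal K_j*\xi_j$ and the $\xi_j$ are independent white noises.

By (3.2) and Sobolev embedding, $|\Phi_i|_{r,\nu_i;B(z,3\nu_i)}$ has uniform Gaussian tails. For $\nu\le\nu_i$, the quantity $[\Phi_i]_{\nu,z}$ is at most $C\nu/\nu_i$ times this variable. Hence
$$[\Phi_{\le j}]_{\nu,z}\ \text{ has uniform Gaussian tails for }\nu\le\nu_j.\tag{3.3}$$
The covariance $\Gamma_j$ of $\Phi_j$ satisfies
$$|\partial^\alpha\Gamma_j|\lesssim\nu_j^{-|\alpha|},\qquad\Gamma_j(0)=\frac{\log2}{2\pi}+O(\nu_j+\varepsilon/\nu_j).\tag{3.4}$$
To see the second formula, replace $1-\hat m$ and $\hat\rho$ by $1$, which produces the stated error. What remains is the integral of $(2\pi)^{-3}(k_0^2+|k'|^4/4)^{-1}$ over a fundamental domain of $k\mapsto2\cdot k$. On the domain $\{1\le|k'|<2\}$ it equals $(\log2)/2\pi$.

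**Step 2: smoothing.** Fix an even mollifier $\omega_0$ supported in $B_1$ and put $X=\omega_0^\mu*H$. Then $\langle X\rangle=\langle H\rangle$. Fix deterministic $\varphi$ and $\omega\in\mathcal T_{r+2,\ell,0}$. By Taylor's formula for $\omega$ and splitting,
$$\|\langle(H-X)[\Phi+\varphi],\omega\rangle\|_p\lesssim M(\mu/\ell)^2e^{r|\varphi|_{r,\ell}}.$$
By Lemma 3 it therefore suffices to prove that
$$S:=\langle X[\Phi+\varphi]-\langle H\rangle,\omega\rangle\quad\text{satisfies}\quad\|S\|_p\lesssim M(\mu/\ell)^be^{C|\varphi|_{r,\ell}}.\tag{3.5}$$

**Step 3: conditional means.** Choose $j_0\le j_1$ with $\nu_{j_0}\in[\ell,2\ell)$ and $\nu_{j_1}\in[\mu,2\mu)$. For $j_0\le j\le j_1$ and deterministic complex $\psi$, let $X^j[\psi]=\mathbb EX[\Phi_{>j}+\psi]$. We claim that
$$|X^j[\psi](z)-\langle H\rangle|\lesssim M(\mu/\nu_j)^b\,e^{C[\psi]_{\nu_j,z}}.\tag{3.6}$$
We may take $z=0$. Write $\Phi_{>j}+\psi=\Phi+(\psi-\Phi_{\le j})$. Then (2.2), (3.3) and Cauchy–Schwarz give
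$$\mathbb E\,|X_q[\Phi_{>j}+\psi](0)|\lesssim Me^{C[\psi]_{\mu,0}}.\tag{3.7}$$

*Charged terms.* Let $q\neq0$, and let $Y=\sum_{j<i\le j_1}\Phi_i$ have covariance $\Gamma$. Then
$$X_q^j[\psi](0)=e^{-\beta^2q^2\Gamma(0)/2}\,\mathbb E\Big(e^{-i\beta qY(0)}X_q\big[\Phi_{>j}+\psi+i\beta q(\Gamma-\Gamma(0))\big](0)\Big).$$
Indeed, for a single exponential of total charge $q$ this follows from the Gaussian characteristic function, and the general case follows by linearity. By (3.4), $|\Gamma-\Gamma(0)|_{r,\mu;B_{3\mu}}\lesssim1$ and $\beta^2\Gamma(0)/2=a\log(\nu_j/\mu)+O(1)$. So (3.7) gives
$$|X_q^j[\psi](0)|\lesssim M(\mu/\nu_j)^ae^{C[\psi]_{\mu,0}}.$$

*The neutral term.* The functional $X_0^j$ is invariant under adding complex constants. Put $\psi_1=\psi-\psi(0)$ and $\psi_2=\psi_1-x\cdot\nabla\psi(0)$. Taylor's formula gives
$$|\psi_n|_{r,\mu;B_{3\mu}}\lesssim(\mu/\nu_j)^n[\psi]_{\nu_j,0},\qquad n=1,2.$$
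By (3.7) and Cauchy's estimates, at $z=0$,
$$X_0^j[\psi]=X_0^j[0]+DX_0^j[0]\psi_1+O\big(M(\mu/\nu_j)^2e^{C[\psi]_{\nu_j,0}}\big),$$
and $|DX_0^j[0]\psi_n|\lesssim M(\mu/\nu_j)^n[\psi]_{\nu_j,0}$. In the even case, reflection symmetry shows that $DX_0^j[0]$ vanishes on linear functions of $x$, so we may replace $\psi_1$ by $\psi_2$. In all cases,
$$|X_0^j[\psi](0)-X_0^j[0](0)|\lesssim M(\mu/\nu_j)^be^{C[\psi]_{\nu_j,0}}.$$
Taking $\psi=\Phi_{\le j}$ and averaging with (3.3) gives $|\langle H\rangle-X_0^j[0](0)|\lesssim M(\mu/\nu_j)^b$. This proves (3.6).

**Step 4: fluctuations.** Let
$$S_j=\mathbb E(S\mid\xi_0,\dots,\xi_j)=\langle X^j[\Phi_{\le j}+\varphi]-\langle H\rangle,\omega\rangle.$$
By (3.6) and (3.3), $S_{j_0}$ satisfies the bound in (3.5).

For $j_0<j\le j_1$, tile $\mathbb R^3$ by parabolic boxes $\square$ of size $\nu_j$. Let $S_j^\square$ be obtained from $S_j$ by resampling $\xi_j$ on $\square$. Revealing the boxes one at a time, the Burkholder and Jensen inequalities give
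$$\|S_j-S_{j-1}\|_p^2\lesssim\sum_\square\|S_j-S_j^\square\|_p^2.$$
Resampling adds a Gaussian field $\psi_\square$ to $\Phi_{\le j}$. By (3.2), $|\psi_\square|_{r,\nu_j;B(z,3\nu_j)}$ is at most
$$e_\square(z):=(1+\operatorname{dist}(z,\square)/\nu_j)^{-5}$$
times a variable with uniform Gaussian tails. By (3.6) and Cauchy's estimate, $X^j[\Phi_{\le j}+\varphi](z)$ therefore changes by $\lesssim M(\mu/\nu_j)^be^{C|\varphi|_{r,\ell}}e_\square(z)$ in $L^p$. Moreover, Cauchy–Schwarz gives
$$\sum_\square\Big(\int|\omega|e_\square\Big)^2\lesssim\nu_j^4\int|\omega|^2\lesssim(\nu_j/\ell)^4.$$
Hence
$$\|S_j-S_{j-1}\|_p\lesssim M(\mu/\nu_j)^b(\nu_j/\ell)^2e^{C|\varphi|_{r,\ell}}.\tag{3.8}$$

For $S-S_{j_1}$, use boxes of size $\mu$ and resample all the $\xi_j$ with $j>j_1$ on $\square$ at once. Define $e_\square$ with $\mu$ in place of $\nu_j$. There are two cases.

* If $\operatorname{dist}(z,\square)\le10\mu$, then $X[\Phi+\varphi](z)$ and its resampled version have the same law, and both have $L^p$ norm $\lesssim Me^{C|\varphi|_{r,\ell}}$.
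* Otherwise, sum (3.2) over $j>j_1$ with $n$ large. This bounds $|\psi_\square|_{r,\mu;B(z,3\mu)}$ by $e_\square(z)$ times a variable with uniform Gaussian tails. We then apply (2.2) to $DH^\Phi$ and use Hölder's inequality.

In both cases the change is $\lesssim Me^{C|\varphi|_{r,\ell}}e_\square(z)$ in $L^p$. As before, $\|S-S_{j_1}\|_p\lesssim M(\mu/\ell)^2e^{C|\varphi|_{r,\ell}}$.

Since $b\le a<2$, summing (3.8) gives (3.5). ∎

## 4. The effective force

From now on, $b=\min(a,1)$ if $a<3/2$, and $b=a$ if $a\ge3/2$, in which case $\rho$ is even. Fix $0<\delta<\delta_1<2-a$, with $\delta$ so close to $2-a$ that
$$(N+1)\delta>2,\qquad2\delta+b>2,\qquad(1-\eta)(2-\delta)<2,\qquad4\delta>3(2-a).\tag{4.1}$$
The third condition can be met precisely because $\eta>1-8\pi/\beta^2$. Note also that $N\delta_1<2$.

For $\mu\in[0,1]$ set $F^1_\mu[u]=\lambda_\varepsilon F(u)$. For $2\le n\le N$ define recursively
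$$H^n_\nu=\sum_{i+j=n}F^i_\nu\star_\nu F^j_\nu,\qquad c^{(n)}=\int_0^1\langle H^n_\nu\rangle\frac{d\nu}\nu,\qquad F^n_\mu=-c^{(n)}+\int_0^\mu H^n_\nu\frac{d\nu}\nu.$$
For fixed $\varepsilon$ the integrals converge because of the factor $\nu^2$ in $\star_\nu$. By induction, $F^n_\mu$ and $H^n_\mu$ are translation invariant, have range $(n-1)\mu/(100N)$ and have charges $|q|\le nq_*$. They commute with $x\mapsto-x$ and are real on real functions. We define
$$c_\varepsilon=\sum_{n=2}^Nc^{(n)},\qquad\mathbb F^n_\mu=(F^n_\mu)^{\Phi_\varepsilon},\qquad\mathbb F_\mu=\sum_{n=1}^N\mathbb F^n_\mu.$$
Then $\mathbb F_0[\varphi]=\lambda_\varepsilon F(\Phi_\varepsilon+\varphi)-c_\varepsilon$ and
$$\mu\partial_\mu\mathbb F_\mu=\mathbb F_\mu\star_\mu\mathbb F_\mu-\mathcal E_\mu,\qquad\mathcal E_\mu=\sum_{i,j\le N,\ i+j>N}\mathbb F^i_\mu\star_\mu\mathbb F^j_\mu.\tag{4.2}$$

Tildes will denote a second approximation $(\tilde\varepsilon,\tilde\rho,\tilde F)$ with the same noise and the same first harmonic. We use the following covariance facts from [HS, Lemmas 3.1, 3.7 and 3.9]. The kernel there differs from $K$ by a $C_c^\infty$ function, which does not affect them.

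On bounded sets,
$$\mathbb E\,\Phi_\varepsilon(z)\tilde\Phi_{\tilde\varepsilon}(0)=-\tfrac1{2\pi}\log(\|z\|+\varepsilon+\tilde\varepsilon)+O(1).\tag{4.3}$$
For $z\ne0$, the left side converges as $\varepsilon,\tilde\varepsilon\to0$ to a limit $Q(z)$ independent of the mollifiers. Finally, the limit
$$C_\rho:=\lim_{\varepsilon\to0}\varepsilon^a\exp\big(\tfrac12\beta^2\,\mathbb E\Phi_\varepsilon(0)^2\big)$$
exists in $(0,\infty)$. This defines $C_\rho$.

**Proposition 5.** *There is $r$ such that, for $n\le N$, $p\ge2$ and $0<\mu\le1$,*
$$\|F^n_\mu\|_{r,\mu,p}\lesssim(\mu\vee\varepsilon)^{n\delta_1-2}.$$
*For fixed $\mu$, $\big\|[\![\mathbb F^n_\mu-\tilde{\mathbb F}^n_\mu]\!]_{r,\mu,0}\big\|_p\to0$ as $\varepsilon,\tilde\varepsilon\to0$.*

*Proof.* Write $\bar\mu=\mu\vee\varepsilon$. We use induction on $n$, increasing $r$ finitely many times.

*The case $n=1$.* For $r\ge\beta q_*$ we trivially have $\|F^1_\mu\|_{r,\mu,p}\lesssim\varepsilon^{-a}$. The neutral part vanishes, so Proposition 4, applied from scale $\varepsilon$, improves this to $\bar\mu^{-a}\le\bar\mu^{\delta_1-2}$.

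For convergence, let $\Psi^q_\varepsilon=\lambda_\varepsilon e^{iq\beta\Phi_\varepsilon}$. By (4.3), the function $\mathbb E\,\Psi^1_\varepsilon(z)\overline{\tilde\Psi^1_{\tilde\varepsilon}(0)}$ is $\lesssim\|z\|^{-2a}$, and it tends to $e^{\beta^2Q(z)}$. For $q\ge2$,
$$\mathbb E\,\Psi^q_\varepsilon(z)\overline{\Psi^q_\varepsilon(0)}\lesssim\|z\|^{-2a}\Big(\frac\varepsilon{\|z\|+\varepsilon}\Big)^{2a(q^2-1)}.$$
Since $2a<4$, the two-point functions of $\Psi^1_\varepsilon-\tilde\Psi^1_{\tilde\varepsilon}$ and of $\Psi^q_\varepsilon$, $q\ge2$, tend to zero in $L^1_{\rm loc}$. So Lemma 3 applies to $\mathbb F^1_\mu-\tilde{\mathbb F}^1_\mu$ with $p=2$ and $M=o(1)$. Interpolation with the uniform bounds gives every $p$.

*The case $n\ge2$.* By (2.4), Hölder's inequality and the induction hypothesis,
$$\|H^n_\nu\|_{r,\nu,p}+|\langle H^n_\nu\rangle|\lesssim(\nu/\bar\nu)^2\,\bar\nu^{\,n\delta_1-2}.\tag{4.4}$$
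Let $\nu\le\mu$. If $\mu\le\varepsilon$, use (2.3). Otherwise use (2.3) to reach scale $\bar\nu$, and then Proposition 4. In both cases,
$$\|H^n_\nu-\langle H^n_\nu\rangle\|_{r,\mu,p}\lesssim(\nu/\bar\nu)^2\,\bar\nu^{\,n\delta_1-2}(\bar\nu/\bar\mu)^b.\tag{4.5}$$
Now
$$F^n_\mu=\int_0^\mu\big(H^n_\nu-\langle H^n_\nu\rangle\big)\frac{d\nu}\nu-\int_\mu^1\langle H^n_\nu\rangle\frac{d\nu}\nu.\tag{4.6}$$
Since $n\delta_1-2+b>0>n\delta_1-2$, both terms are $\lesssim\bar\mu^{n\delta_1-2}$.

For convergence, subtract the two versions of (4.6). For fixed $\nu$, the differences of the integrands tend to zero by the induction hypothesis, the bilinearity of $\star_\nu$, (2.3), (2.4) and (3.1). For fixed $\mu$, (4.5) is bounded by a constant times a positive power of $\nu$, uniformly in $\varepsilon$, and (4.4) is bounded on $[\mu,1]$. Dominated convergence finishes the proof. ∎

Fix this $r$ from now on. For a space-time set $U$ put
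$$\mathsf n_U(\mu)=\sum_{n=1}^N\mu^{2-n\delta}\sup_{z\in U}[\![\mathbb F^n_\mu]\!]_{r,\mu,z},\qquad A_U=\Big(\int_0^{1/100}\mathsf n_U(\mu)^2\frac{d\mu}\mu\Big)^{1/2}.$$
Define $\mathsf n^\Delta_U$ and $A^\Delta_U$ in the same way from $\mathbb F^n-\tilde{\mathbb F}^n$.

On a torus, we view the noise as periodic and keep the same deterministic functionals $F^n_\mu$. For $\mu\le1/100$, the seminorms at $z$ involve only the noise in $B(z,1/4)$. They therefore have the same law as on the plane.

For $U=[0,T]\times\mathbb T_R$, a partition of unity bounds the supremum over $z$ by a constant times a maximum over $O(R^2\mu^{-4})$ points. This costs a factor $(R^2\mu^{-4})^{1/p}$ in $L^p$. So for $p>4/(\delta_1-\delta)$, Proposition 5 and dominated convergence give
$$\|A_U\|_p\lesssim R^{2/p},\qquad\|A^\Delta_U\|_p\to0\quad(\varepsilon,\tilde\varepsilon\to0).\tag{4.7}$$

## 5. An interior estimate

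This section and the next are deterministic. If $w$ has bounded oscillation, then $Lw$ tested at scale $\ell$ is trivially $O(\ell^{-2})$. For solutions we gain a factor $\ell^\delta$.

**Proposition 6.** *Let $B=B(z_0,\ell)$ with $\ell\le1$. Let $v,w$ be real and smooth on $B$, with*
$$Lw=f:=\mathbb F_0[v+w],\qquad\operatorname{osc}_Bw\le2,\qquad\inf_{c\in\mathbb R}|v-c|_{r,\ell;B}\lesssim1,\qquad A_B\le A.$$
*Then for $\omega\in\mathcal T_{r,\ell/200,z_0}$,*
$$|\langle f,\omega\rangle|\lesssim A\ell^{\delta-2}.\tag{5.1}$$
*If $(\tilde{\mathbb F},\tilde v,\tilde w)$ satisfies the same hypotheses, then*
$$|\langle f-\tilde f,\omega\rangle|\lesssim\ell^{\delta-2}\Big(A\|w-\tilde w\|_{L^\infty(B)}+A\min\big(1,|v-\tilde v|_{r,\ell;B}\big)+A^\Delta_B\Big).\tag{5.2}$$

*Proof.* Let $c_0$ be a small constant. If $A\ell^\delta\ge c_0$, both bounds follow by moving $L$ onto $\omega$. So assume $A\ell^\delta<c_0$.

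Write $\mathsf n=\mathsf n_B$ and $d(z)=\ell-\|z-z_0\|$. Where $d\ge2\nu$, define
$$\varphi_\nu=v+m^\nu*w,\qquad\mathcal R_\nu=f-\mathbb F_\nu[\varphi_\nu].$$
By (2.1), $\nu\partial_\nu\varphi_\nu=-\nu^2g^\nu*f$. Hence (4.2) gives
$$\nu\partial_\nu\mathcal R_\nu=\mathcal E_\nu[\varphi_\nu]+D\mathbb F_\nu[\varphi_\nu](\nu^2g^\nu*\mathcal R_\nu),\qquad\mathcal R_0=0.\tag{5.3}$$

For $\nu\le d(z)/10$, the hypotheses give $[\varphi_\nu]_{\nu,z}\lesssim1$. For such $(\nu,z)$ let $\varrho(\nu,z)=\sup_{\omega\in\mathcal T_{r,\nu,z}}|\langle\mathcal R_\nu,\omega\rangle|$. Integration by parts and (2.2) give the crude bound
$$\varrho(\nu,z)\lesssim\nu^{-2}\big(1+\mathsf n(\nu)\nu^\delta\big).\tag{5.4}$$
Set
$$Y=\sup\{d(z)^2\varrho(\mu,z):\ 0<\mu\le d(z)/100\}.$$
This is finite, because $\mathcal R_\mu$ is bounded uniformly in $\mu$ for fixed $\varepsilon$.

Fix $\mu\le d(z)/100$, and let $\nu\le\mu$ and $z'\in B(z,5\mu)$. Then $d(z')\ge0.95\,d(z)$. Either $\nu\le d(z')/100$ and the definition of $Y$ applies, or $\nu\gtrsim d(z)$ and we use (5.4). Thus
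$$\varrho(\nu,z')\lesssim d(z)^{-2}\big(Y+1+\mathsf n(\nu)\nu^\delta\big).$$
Integrate (5.3) against a test function in $\mathcal T_{r,\mu,z}$, splitting it at scale $\nu$ for each $\nu$. By (2.2),
$$\varrho(\mu,z)\lesssim\int_0^\mu\Big(\mathsf n(\nu)^2\nu^{(N+1)\delta-2}+\mathsf n(\nu)\nu^\delta\sup_{z'\in B(z,5\mu)}\varrho(\nu,z')\Big)\frac{d\nu}\nu.$$
Since $(N+1)\delta>2$ and $N\ge1$, Cauchy–Schwarz yields
$$Y\lesssim A^2\ell^{2\delta}+A\ell^\delta(Y+1).$$
For small $c_0$ this gives $Y\lesssim A\ell^\delta$. For every $\mu\in[\ell/200,\ell/100]$ we obtain
$$|\langle f,\omega\rangle|\le|\langle\mathcal R_\mu,\omega\rangle|+|\langle\mathbb F_\mu[\varphi_\mu],\omega\rangle|\lesssim(A+\mathsf n(\mu))\ell^{\delta-2}.$$
Averaging over $\mu$ proves (5.1).

For (5.2), let $\mathsf n$ now denote the sum of the two densities, and put
$$e=\|w-\tilde w\|_{L^\infty(B)}+|v-\tilde v|_{r,\ell;B},\qquad\mathsf n'=e\,\mathsf n+\mathsf n^\Delta_B,\qquad A'=eA+A^\Delta_B.$$
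We have $|\varphi_\nu-\tilde\varphi_\nu|_{r,\nu;B(z,3\nu)}\lesssim e$. Apply (2.2) along the segment from $\varphi_\nu$ to $\tilde\varphi_\nu$. After testing at scale $\nu$, we get the following bounds.

* The difference $\mathbb F_\nu[\varphi_\nu]-\tilde{\mathbb F}_\nu[\tilde\varphi_\nu]$ is $\lesssim\mathsf n'\nu^{\delta-2}$. So is the difference of the first derivatives in any direction of unit norm.
* The difference $\mathcal E_\nu[\varphi_\nu]-\tilde{\mathcal E}_\nu[\tilde\varphi_\nu]$ is $\lesssim\mathsf n\,\mathsf n'\nu^{(N+1)\delta-2}$.
* In place of (5.4), $\mathcal R_\nu-\tilde{\mathcal R}_\nu$ is $\lesssim\nu^{-2}(e+\mathsf n'\nu^\delta)$.

Define $Y'$ like $Y$, using $\mathcal R-\tilde{\mathcal R}$. Subtracting the two versions of (5.3) and estimating as before gives
$$Y'\lesssim AA'\ell^{2\delta}+A'\ell^\delta(Y+1)+A\ell^\delta(Y'+e).$$
Thus $Y'\lesssim A'\ell^\delta$. Averaging over $\mu$ gives $|\langle f-\tilde f,\omega\rangle|\lesssim A'\ell^{\delta-2}$. This is (5.2) when $|v-\tilde v|_{r,\ell;B}\le1$. Otherwise (5.2) follows from (5.1). ∎

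## 6. Global bounds and weighted stability

Fix $T$. For $U\subset(0,T]\times\mathbb R^2$ put
$$\|v\|_{\eta,U}=\max_{|\alpha|\le r}\sup_{(t,x)\in U}t^{(|\alpha|-\eta)/2}|\partial^\alpha v(t,x)|.$$
A *system of size $\Lambda\ge1$* is a spatially periodic pair $(\mathbb F,v)$, with $v$ real and smooth for $t>0$, such that $A_U\le\Lambda$ and $\|v\|_{\eta,U}\le\Lambda$ for $U=(0,T]\times\mathbb R^2$. Its *solution* is the solution of $Lw=\mathbb F_0[v+w]$ with $w(0)=0$.

No constant below depends on the period. Exponents of $\Lambda$ depend only on $\delta$ and $\eta$. By (4.1),
$$\sigma:=1-(1-\eta)(2-\delta)/2\in(0,\delta/2).$$
Call $w$ *$\ell_*$-regular* if $|w(z)-w(z')|\le2$ whenever $\|z-z'\|\le\ell_*$.

Let $0\le t_0<t\le T$, $h=t-t_0$ and $\ell_*\le1$. For $s\in(t_0,t)$ put
$$\ell(s)=\tfrac12\min\big\{\ell_*,\ (s-t_0)^{1/2},\ (t-s)^{1/2},\ \Lambda^{-1}s^{(1-\eta)/2}\big\}.$$
Each ball $B((s,y),\ell(s))$ lies in the slab $(t_0,t)\times\mathbb R^2$, and $\ell$ varies on it by a bounded factor. On this ball,
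$$\ell(s)^{|\alpha|}|\partial^\alpha v|\lesssim s^{|\eta|(|\alpha|-1)/2}\lesssim1\qquad(1\le|\alpha|\le r).$$
So Proposition 6 applies on it to every $\ell_*$-regular solution. Also,
$$\int_{t_0}^t\ell(s)^{\delta-2}ds\lesssim h\ell_*^{\delta-2}+\Lambda^2h^\sigma,\qquad\int_{t_0}^t\ell(s)^{\delta-2}s^{-\sigma/2}ds\lesssim\ell_*^{\delta-2}+\Lambda^2.\tag{6.1}$$

Bounds on these balls can be inserted in Duhamel's formula. Let $k\in\{0,1\}$, and let $\mathsf b(s)=\ell(s)^{\delta-2}(b_1+b_2s^{-\sigma/2})$ with constants $b_1,b_2\ge0$. Suppose that $f$ is bounded and $|\langle f,\omega\rangle|\le\mathsf b(s)e^{k|y|}$ for all $(s,y)$ in the slab and all $\omega\in\mathcal T_{r,\ell(s)/200,(s,y)}$. Then
$$\Big|\int_{t_0}^tP_{t-s}f(s)\,ds\Big|(x)\lesssim e^{k|x|}\int_{t_0}^t\mathsf b(s)\,ds.\tag{6.2}$$
To prove this, take a Whitney partition of unity $(\vartheta_i)$ of the slab. Here $\vartheta_i$ is supported in $B((s_i,y_i),\ell_i/200)$ with $\ell_i=\ell(s_i)$, the balls have bounded overlap, and $|\vartheta_i|_{r,\ell_i}\lesssim1$. Since $\ell_i^2\le(t-s_i)/4$, the function $G((t,x)-\cdot)\vartheta_i$ is an admissible test function times a factor
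$$\lesssim\ell_i^4\,(t-s_i)^{-1}e^{-c|x-y_i|^2/(t-s_i)}.$$
Summing over $i$ and comparing the sum with an integral gives (6.2).

By (5.1), (6.1) and (6.2), every solution of $Lw=\mathbb F_0[v+w]$ that is $\ell_*$-regular on the slab satisfies
$$\|w(t)-P_hw(t_0)\|_\infty\lesssim\Lambda h\ell_*^{\delta-2}+\Lambda^3h^\sigma.\tag{6.3}$$

**Proposition 7.** *The solution of a system of size $\Lambda$ satisfies $\|w\|_\infty\lesssim\Lambda^C$ on $[0,T]\times\mathbb R^2$. It is $\ell_*$-regular for some $\ell_*\gtrsim\Lambda^{-C}$.*

*Proof.* Choose $\tau\asymp\Lambda^{-3/\sigma}$ so that (6.3), with $\ell_*=1$ and $h\le\tau$, gives the bound $1/2$. Let $W$ solve the same equation, starting from a constant $c$ at time $t_0$. As long as $|W-c|\le1$, the function $W$ is $1$-regular, so (6.3) improves the bound to $1/2$. By continuity, $|W-c|\le1/2$ on $[t_0,t_0+\tau]\cap[0,T]$.

The nonlinearity is pointwise and Lipschitz, so the classical comparison principle applies. Taking $c=\pm\|w(t_0)\|_\infty$ and iterating gives $\|w\|_\infty\le M:=1+T/\tau$.

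Since $w$ is uniformly continuous, there is a largest $\ell_*\in(0,1]$ for which it is $\ell_*$-regular. Suppose $\ell_*\le1/2$, and put $h=(EM\ell_*)^2$ with a constant $E\ge2$. Let $z=(t,x)$ and $z'=(t',x')$ satisfy $t\le t'$ and $\|z-z'\|\le2\ell_*$. Put $t_0=\max(0,t-h)$, so that $t'-t_0\le2h$.

The values of $P_{\cdot-t_0}w(t_0)$ at $z$ and $z'$ differ by $\lesssim M\ell_*h^{-1/2}=1/E$; if $t_0=0$, both vanish. So (6.3) gives
$$|w(z)-w(z')|\lesssim E^{-1}+\Lambda E^2M^2\ell_*^\delta+\Lambda^3(EM\ell_*)^{2\sigma}.$$
Fix $E$ large. If $\ell_*\le c\Lambda^{-C}$ for suitable $c$ and $C$, it follows that $w$ is $2\ell_*$-regular. This contradicts maximality. ∎

Put $\|f\|_*=\sup_xe^{-|x|}|f(x)|$ and $U_x=(0,T]\times\{y:|y-x|\le2\}$.

**Proposition 8.** *Consider two systems of size $\Lambda$. Let $\vartheta=\min(1,\sigma/|\eta|)$ and*
$$\mathfrak d(x)=A^\Delta_{U_x}+\|v-\tilde v\|_{\eta,U_x}^\vartheta.$$
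*Then, for some $C_1=C_1(\delta,\eta)\ge1$,*
$$\sup_{t\le T}\|w(t)-\tilde w(t)\|_*\le\exp(C\Lambda^{C_1})\,\|\mathfrak d\|_*.$$

*Proof.* By Proposition 7, both solutions are $\ell_*$-regular with $\ell_*\gtrsim\Lambda^{-C}$. On $B=B((s,y),\ell(s))$ we have $|v-\tilde v|_{r,\ell(s);B}\lesssim s^{\eta/2}\|v-\tilde v\|_{\eta,U_y}$. Since $\min(1,X)\le X^\vartheta$, it follows that
$$\min\big(1,|v-\tilde v|_{r,\ell(s);B}\big)\lesssim s^{-\sigma/2}\mathfrak d(y).$$
Let $e(t)=\|w(t)-\tilde w(t)\|_*$. Then (5.2), (6.1) and (6.2) give
$$e(t)\le Ce(t_0)+C\Lambda^C(t-t_0)^\sigma\sup_{[t_0,t]}e+C\Lambda^C\|\mathfrak d\|_*.$$
The middle term can be absorbed on intervals of length $c\Lambda^{-C/\sigma}$. Iterating over $O(\Lambda^{C/\sigma})$ such intervals proves the claim. ∎

## 7. Proof of Theorem 1

Put $v_\varepsilon=Z_\varepsilon-\Phi_\varepsilon$. Then $Lw_\varepsilon=\mathbb F_0[v_\varepsilon+w_\varepsilon]$ and $w_\varepsilon(0)=0$. By (2.1),
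$$Lv_\varepsilon=m*\xi_\varepsilon,\qquad v_\varepsilon(0)=u_0-\Phi_\varepsilon(0).$$

**The torus.** Let $U=(0,T]\times\mathbb T_R$. By the smoothing bounds for $P_t$, the pair $(\mathbb F,v_\varepsilon)$ is a system of size
$$\Lambda=C\big(1+\|u_0\|_{C^\eta}+A_U+\|\Phi_\varepsilon(0)\|_{C^\eta}+|m*\xi_\varepsilon|_{r,1;U}\big).\tag{7.1}$$
Standard Gaussian estimates, valid for every $\eta<0$, show that the last two terms have $L^p$ norm $\lesssim R^{2/p}$ for large $p$. They also show that $\Phi_\varepsilon(0)$ and $m*\xi_\varepsilon$ converge in these norms, with limits independent of $\rho$.

Together with (4.7), this shows that $\Lambda$ is tight as $\varepsilon\to0$. It also shows that $\|\mathfrak d\|_*\to0$ in probability for any two approximations with the same first harmonic and with initial data converging to $u_0$. Proposition 8 gives $w_\varepsilon-\tilde w_{\tilde\varepsilon}\to0$ uniformly on $[0,T]\times\mathbb T_R$, in probability. This proves (a) and (b) on the torus. The statement about $u_\varepsilon$ follows from the standard convergence of $Z_\varepsilon$.

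**The plane.** For $R=2^n$, let $\xi^R$ be the periodic extension of the restriction of $\xi$ to $\mathbb R\times[-R/2,R/2)^2$. Let $u_0^R$ be the periodic extension of $\psi(\cdot/R)u_0$, where $\psi\in C_c^\infty((-\frac12,\frac12)^2)$ equals $1$ on $[-\frac13,\frac13]^2$. Denote the corresponding objects by $w_\varepsilon^R$, $v_\varepsilon^R$, $Z_\varepsilon^R$ and $\Lambda_\varepsilon^R$.

Take $\gamma=1/(2C_1)$. We have $\|u_0^R\|_{C^\eta}\lesssim R^\gamma\|(1+|x|^2)^{-\gamma/2}u_0\|_{C^\eta}$. Use the moment bounds for the other terms of (7.1) with large $p>2/\gamma$, and sum over dyadic $R$. This gives
$$\Lambda^R_\varepsilon\le\Xi_\varepsilon R^\gamma\quad\text{for all dyadic }R,$$
where the family $(\Xi_\varepsilon)$ is tight.

Compare the systems of periods $R$ and $2R$ at the same $\varepsilon$, with $R$ large. Put $\Lambda=\Xi_\varepsilon(2R)^\gamma$.

* If $|x|\le R/8$, then $A^\Delta_{U_x}=0$ by locality. Moreover, $v^R_\varepsilon-v^{2R}_\varepsilon$ solves a heat equation whose data and forcing are $O(\Lambda)$ in the norms of (7.1) and vanish for $|y|\le R/4$. The Gaussian decay of $G$ and its derivatives gives $\|v^R_\varepsilon-v^{2R}_\varepsilon\|_{\eta,U_x}\lesssim\Lambda e^{-R}$.
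* If $|x|>R/8$, we use $\mathfrak d(x)\lesssim\Lambda$.

Thus $\|\mathfrak d\|_*\lesssim\Lambda e^{-cR}$, and Proposition 8 yields
$$\sup_{t\le T}\|w^R_\varepsilon(t)-w^{2R}_\varepsilon(t)\|_*\le\exp\big(C\,\Xi_\varepsilon^{C_1}R^{1/2}-cR\big).\tag{7.2}$$

For fixed $\varepsilon$, we have $Z^R_\varepsilon\to Z_\varepsilon$ pointwise for $t>0$. Since $F$ is bounded and Lipschitz, iterating Duhamel's formula gives
$$|w_\varepsilon-w^R_\varepsilon|(t)\le C_{\varepsilon,T}\int_0^tP_{t-s}\min\big(1,|Z_\varepsilon-Z^R_\varepsilon|(s)\big)\,ds.$$
Hence $w^R_\varepsilon\to w_\varepsilon$ pointwise as $R\to\infty$. We may therefore sum (7.2) over dyadic periods. By tightness of $\Xi_\varepsilon$, for every $s>0$,
$$\lim_{R\to\infty}\sup_\varepsilon\mathbb P\Big(\sup_{t\le T}\|w_\varepsilon(t)-w^R_\varepsilon(t)\|_*>s\Big)=0.$$
For fixed $R$, the processes $w^R_\varepsilon$ converge to a limit independent of $\rho$ and of the higher harmonics. This proves (a) and (b) on the plane, and also (d).

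**Proof of (c).** Write $F(u)=\sum_qa_qe^{iq\beta u}$, so that $a_{-q}=\overline{a_q}$. Then
$$\langle H^2_\nu\rangle=\lambda_\varepsilon^2\nu^2\int g^\nu(y)\sum_qi\beta q\,|a_q|^2\,\mathbb Ee^{iq\beta(\Phi_\varepsilon(0)-\Phi_\varepsilon(-y))}\,dy=0,$$
because the summand is odd in $q$. So $c^{(2)}=0$ whenever it is defined. If $\beta^2<16\pi/3$, then $N\le2$, and hence $c_\varepsilon=0$.

Now suppose that $F(2u_*-u)=-F(u)$. If the $F^i_\nu$ with $i<n$ have this symmetry, then so does $H^n_\nu$. Since $\Phi_\varepsilon$ and $-\Phi_\varepsilon$ have the same law, (3.1) gives $\langle H^n_\nu\rangle=0$. So $c^{(n)}=0$, and $F^n_\mu$ has the symmetry too. By induction, $c_\varepsilon=0$. ∎

## 8. Proof of Theorem 2

Here $a\ge4/3$, so $N\ge3$.

### Asymptotics of the counterterm

By (4.4) and (4.1), $c^{(n)}=O(\varepsilon^{n\delta_1-2})=o(\varepsilon^{4-3a})$ for $n\ge4$. Since $c^{(2)}=0$, we have $F^2_\mu[u]=\lambda_\varepsilon^2F'(u)\,K_\mu*F(u)$. Differentiating in $\mu$ then verifies that
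$$\int_0^\mu H^3_\nu[u]\frac{d\nu}\nu=\lambda_\varepsilon^3\Big(F'(u)\,K_\mu*\big(F'(u)\,K_\mu*F(u)\big)+\tfrac12F''(u)\big(K_\mu*F(u)\big)^2\Big).$$

The neutral triples $(q_0,q_1,q_2)$ are the permutations of $\pm(1,1,-2)$. In the first term they carry the factor $-\beta^2q_0q_1$, and in the second the factor $-\beta^2q_0^2/2$. Place the double charge at $0$ and the other two at $z,z'$. Summing over the positions of the double charge leads to the kernel
$$\begin{aligned}\mathcal G(z,z')={}&G(z-z')G(z')-2G(z)G(-z')-2G(-z)G(z-z')\\&+2G(-z)G(-z')+G(z-z')G(z).\end{aligned}$$
Put $\nabla_{z,z'}f=f(z+\cdot)+f(z'+\cdot)-2f$, and define
$$W_\rho(z,z')=\exp\Big(-\frac{\beta^2}2\|\nabla_{z,z'}(G*\rho)\|_{L^2}^2\Big),\qquad I(\rho)=\iint W_\rho\,\mathcal G\,dz\,dz'.\tag{8.1}$$
Let $W^\varepsilon$ and $I^\varepsilon$ be the same quantities with $G$ replaced by $K_{1/\varepsilon}$. Rescaling by $\varepsilon$ gives
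$$c^{(3)}=-\beta^2\lambda_\varepsilon^3\varepsilon^4\cdot2\operatorname{Re}(a_1^2a_{-2})\,I^\varepsilon,\qquad2\operatorname{Re}(a_1^2a_{-2})=\tfrac14\zeta_1^2\zeta_2\sin(2\theta_1-\theta_2).$$

We have $|\partial^\alpha(K_{1/\varepsilon}*\rho)(z)|\lesssim(1+\|z\|)^{-2-|\alpha|}$ uniformly in $\varepsilon$. Hence $W^\varepsilon\to W_\rho$ pointwise.

For a dominating function, let $\mathsf D(z)=\frac12\beta^2\,\mathbb E(\Phi_\varepsilon(\varepsilon\cdot z)-\Phi_\varepsilon(0))^2$. By (4.3), $\mathsf D(z)=2a\log(1+\|z\|)+O(1)$ for $\|z\|\lesssim1/\varepsilon$. Using $1+\|z-z'\|\le(1+\|z\|)(1+\|z'\|)$, we get on the domain of integration
$$W^\varepsilon(z,z')=e^{\mathsf D(z-z')-2\mathsf D(z)-2\mathsf D(z')}\lesssim(1+\|z\|)^{-2a}(1+\|z'\|)^{-2a}.$$
Moreover $G(z)\lesssim\|z\|^{-2}$, and $\sup_z\int\|z-z'\|^{-2}(1+\|z'\|)^{-s}dz'<\infty$ for $s>2$. Dominated convergence gives $I^\varepsilon\to I(\rho)$, which proves the formula for $c_\varepsilon$. Since $\frac9{10}\cdot2a>2$, the same bounds show that
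$$W_\rho^{9/10}\,\mathcal G\in L^1.\tag{8.2}$$

### The coefficient does not vanish identically

Fix an even mollifier $\rho_0$. If $\omega\in C_c^\infty$ is real with $\int\omega=0$, then $|G*\omega|\lesssim(1+\|z\|)^{-3}$, so $G*\omega\in L^2$. Expand the square in (8.1) as a polynomial in $s$. Young's inequality gives, also for complex $s$,
$$|W_{\rho_0+s\omega}|\le W_{\rho_0}^{9/10}\exp\big(C|s|^2\|G*\omega\|_{L^2}^2\big).\tag{8.3}$$
By (8.2), the function $s\mapsto I(\rho_0+s\omega)$ is entire.

Take real functions $0\ne\psi_0\in C_c^\infty(\mathbb R)$ and $\psi_1\in C_c^\infty(\mathbb R^2)$, with $\psi_1$ even and $\|\psi_1\|_{L^2}=1$. Put
$$f_n(t,x)=\psi_0(t)\,n^{-1}\psi_1(x/n),\qquad\omega_n=\partial_tf_n.$$
The multiplier $ik_0/(ik_0+|k'|^2/2)$ is bounded by $1$ and tends to $1$ as $k'\to0$ for $k_0\ne0$. Hence $\|G*\omega_n-f_n\|_{L^2}\to0$. Also $f_n\to0$ weakly in $L^2$. Writing $t,t'$ for the time coordinates of $z,z'$, it follows that for fixed $M$,
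$$W_{\rho_0+M\omega_n}(z,z')\to W_{\rho_0}(z,z')\,e^{-\beta^2M^2V(t,t')/2},$$
where $V(t,t')=\|\psi_0(t+\cdot)+\psi_0(t'+\cdot)-2\psi_0\|_{L^2}^2$. By (8.2) and (8.3),
$$\lim_{n\to\infty}I(\rho_0+M\omega_n)=\iint J(t,t')\,e^{-\beta^2M^2V(t,t')/2}\,dt\,dt',\tag{8.4}$$
where $J=\iint W_{\rho_0}\mathcal G\,dx\,dx'$ belongs to $L^1(\mathbb R^2)$.

As a function of $(x,x')$, each product of heat kernels in $\mathcal G$ is either zero or a probability density. These densities concentrate at $0$ as $(t,t')\to0$. Since $W_{\rho_0}$ is bounded and continuous with $W_{\rho_0}(0,0)=1$, we get as $(t,t')\to0$
$$J=\mathbf 1_{t>t'>0}-2\,\mathbf 1_{t>0>t'}-2\,\mathbf 1_{0>t>t'}+2\,\mathbf 1_{t,t'<0}+\mathbf 1_{t>\max(t',0)}+o(1).$$
The function $V$ is invariant under $(t,t')\mapsto(t',t)$ and $(t,t')\mapsto(-t,-t')$. So in (8.4) we may replace $J$ by its average over these symmetries, which is
$$\mathbf 1_{tt'>0}-\tfrac12\,\mathbf 1_{tt'<0}+o(1).$$

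Near the origin, $V^{1/2}=|t+t'|\,\|\psi_0'\|_{L^2}+O(t^2+t'^2)$. Outside any neighbourhood of the origin, $V$ is bounded below, because pairing with $\psi_0$ gives
$$V^{1/2}\|\psi_0\|_{L^2}\ge\tfrac12\|\psi_0-\psi_0(t+\cdot)\|_{L^2}^2+\tfrac12\|\psi_0-\psi_0(t'+\cdot)\|_{L^2}^2.$$
Fix a small neighbourhood of the origin and let $M\to\infty$. There are three contributions to (8.4).

* The complement of the neighbourhood contributes $O(e^{-cM^2})$.
* Its part with $tt'>0$ contributes $O(M^{-2})$.
* On its part with $tt'<0$, the integrand is negative. On the set where $|t+t'|\le M^{-1}$ and $M^{-1/2}\le t\le2M^{-1/2}$, we have $M^2V\lesssim1$. So this part contributes at most $-cM^{-3/2}$.

Thus (8.4) is negative for large $M$, and there is an even mollifier $\rho_1$ with $I(\rho_1)\ne0$.

For any even mollifier $\rho$, the entire function $s\mapsto I((1-s)\rho+s\rho_1)$ is therefore nonzero for all small $s>0$. This proves density. If $\rho\ge0$ is strictly positive on the support of $\rho_1$, these mollifiers are nonnegative for small $s$.

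### The equation without the counterterm

Write $\bar u_\varepsilon=Z_\varepsilon+c_\varepsilon t+\bar w_\varepsilon$. Then
$$L\bar w_\varepsilon=\mathbb F_0[v_\varepsilon+c_\varepsilon t+\bar w_\varepsilon],\qquad\bar w_\varepsilon(0)=0.$$
Let $\Lambda$ be the tight quantity (7.1).

(a) Here $|c_\varepsilon|\to\infty$. The function $v_\varepsilon+c_\varepsilon t$ satisfies the hypothesis of Proposition 6 on the balls of Section 6, provided that $\ell_*\le|c_\varepsilon|^{-1/2}$. So (6.3) holds for this equation with $\ell_*=|c_\varepsilon|^{-1/2}$. The comparison argument in Proposition 7 then works with a time step $\tau\gtrsim\Lambda^{-C}|c_\varepsilon|^{\delta/2-1}$. It gives
$$\|\bar w_\varepsilon\|_{L^\infty([0,T]\times\mathbb T_R)}\lesssim\Lambda^C|c_\varepsilon|^{1-\delta/2}.$$
Hence $\bar w_\varepsilon/c_\varepsilon\to0$ uniformly in probability, which proves (a).

(b) Here $c_\varepsilon\to\kappa$, so $v_\varepsilon+c_\varepsilon t$ converges in $\|\cdot\|_{\eta,U}$. By Proposition 8, $\bar w_\varepsilon$ converges, and therefore so does $\bar u_\varepsilon$.

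Let $e(t)=\sup_{s\le t}\|\bar w_\varepsilon(s)-w_\varepsilon(s)\|_\infty$. The two systems have the same $\mathbb F$. On every ball $B$ of radius $\ell$ inside $(0,t)\times\mathbb R^2$, their functions $v$ differ by $O(t)$ in $|\cdot|_{r,\ell;B}$. So (5.2), (6.1), (6.2) and Proposition 7 give
$$e(t)\lesssim\Lambda^Ct^\sigma(e(t)+t).$$
Hence $e(t)\lesssim\Lambda^Ct^{1+\sigma}$ for $t\le c\Lambda^{-C/\sigma}$. Let $\varepsilon\to0$ and then $t\to0$. By tightness of $\Lambda$, we obtain $(\bar u(t)-u(t))/t\to\kappa$ uniformly in $x$, in probability. For $\zeta_2=0$ the limit without counterterm is $u$, by Theorem 1(b) and (c). So the limit depends on the second harmonic. ∎
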